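\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,latexsym}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorema}{Theorem A (Wolff)}
\newtheorem*{theoremb}{Theorem B (Treil)}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Da}{\mathcal{D}_{\alpha}}
\newcommand{\Ma}{\mathcal{M}(\mathcal{D}_{\alpha})}
\newcommand{\db}{\bar{\partial}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[The Sharp Form of Wolff's Ideal Theorem]
{The Sharp Form of Wolff's Ideal Theorem in the Multiplier Algebra on Dirichlet Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal size condition under which a power $H^m$, $m\ge2$, of a
multiplier on Dirichlet space belongs to the ideal with generators
$F=(f_1,f_2,\dots)$. It is $|H|^m\le C|F|^2/\log(e/|F|)$. We also show that the
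best bound in the corona theorem has order $\delta^{-2}\log(1/\delta)$, both for
these multipliers and for $H^\infty(\D)$.
\end{abstract}
\maketitle

Carleson's corona theorem [C] says that $f_1,\dots,f_n$ generate $H^\infty(\D)$ as
an ideal when $|F|=(\sum_j|f_j|^2)^{1/2}$ is bounded away from zero on the unit
disk $\D$. If $\delta\le|F|\le1$ and $\delta$ is small, Uchiyama's estimate (see
[N, Appendix 3]) gives a solution of $\sum f_jg_j=1$ with
$\sup(\sum|g_j|^2)^{1/2}\le C\delta^{-2}\log(1/\delta)$, even for infinitely many
generators. The basic result on proper ideals is the following; see [G].

\begin{theorema}
If $H,f_1,\dots,f_n\in H^\infty(\D)$ and $|H|\le|F|$ on $\D$, then $H^3$ lies in
the ideal generated by $f_1,\dots,f_n$.
\end{theorema}

Treil [T1] proved that the corona bound cannot be smaller than
$c\,\delta^{-2}\log\log(1/\delta)$, and he deduced that the cube in Theorem A
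cannot be replaced by the square. Later, improving on work of Lin, Cegrell and
Pau, he obtained the following criterion [T2]. Another proof is in Hartz and
Wick [HW].

\begin{theoremb}
Let $\psi\ge0$ be bounded and nonincreasing on $[0,\infty)$, with
$\int_0^\infty\psi<\infty$. If $H,f_j\in H^\infty(\D)$, $|F|\le1$ and
$|H|\le|F|^2\psi(\log|F|^{-2})$, then $H=\sum f_jg_j$ for some analytic $g_j$ with
$\sum|g_j|^2$ bounded.
\end{theoremb}

The corona theorem for multipliers on Dirichlet space is due to Tolokonnikov [To].
Trent [Tr] allowed infinitely many generators, with a bound of order $\delta^{-3}$,
and Luo [L] treated finitely many generators for superharmonic weights. Banjade and
Trent proved the analogue of Theorem A for Dirichlet space [BT1] and for weighted
Dirichlet spaces [BT2]. We know of no earlier counterpart of Theorem B, or of
Treil's counterexample, in these algebras.

Here we determine the exact size condition in the theorems of Banjade and Trent.
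It corresponds to $\psi(x)=1/(1+x)$, so it is weaker than every condition in
Theorem B. The examples which prove its sharpness also settle the two questions
about $H^\infty(\D)$ left by the results above: Uchiyama's bound is optimal
(Theorem 3), and the integral condition in Theorem B is necessary (Theorem 4).

\medskip
For $0\le\alpha\le1$ and an analytic function $f=\sum a_nz^n$ on $\D$ with values
in a Hilbert space, put
\[
\|f\|_\alpha^2=\sum_{n\ge0}(n+1)^\alpha|a_n|^2,\qquad
[f]_\alpha^2=\sum_{n\ge1}n^\alpha|a_n|^2\asymp\int_\D|f'|^2\,dA_\alpha,
\]
where $dA_\alpha=(1-|z|^2)^{1-\alpha}dA$ and $dA$ is area measure. The scalar
functions of finite norm form the space $\Da$, and $\Ma$ is its multiplier algebra.
Thus $\mathcal D_1=\mathcal D$ is Dirichlet space and
$\mathcal M(\mathcal D_0)=H^\infty(\D)$. Normalized arc length on $\T=\partial\D$
is denoted by $\sigma$. The letters $C,c$ stand for positive constants depending
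at most on $\alpha$.

For finite or infinite sequences $F=(f_j)$ and $G=(g_j)$ we write
$F\cdot G=\sum f_jg_j$. By $M_F$ we always mean the column operator
$h\mapsto(f_jh)_j$ from $\Da$ to $\bigoplus\Da$, called $M_F^C$ in [BT1]. Recall
that $\|F\|_\infty\le\|M_F\|$. Hence the product rule gives
\begin{equation}\label{carl}
\int_\D|F'h|^2\,dA_\alpha\le C\|M_F\|^2\|h\|_\alpha^2 .
\end{equation}
Let $\beta_a(z)=(a-z)/(1-\bar az)$. For $\alpha<1$ the kernel
$(1-z\bar w)^{\alpha-1}$ defines an equivalent norm on $\Da$, in which
$h\mapsto(h\circ\beta_a)(\beta_a')^{(1-\alpha)/2}$ is unitary. For $\alpha=1$ we
have $[h\circ\beta_a]_1=[h]_1$.

\medskip
Our main results are the next two theorems.

\begin{theorem}
Let $0<\alpha\le1$, let $m\ge2$ be an integer, and let
$H,f_1,f_2,\ldots\in\Ma$. Suppose that
\begin{align*}
&(\mathrm a)\;\;\|M_F\|\le1\\
\text{and}\quad&(\mathrm b)\;\;|H(z)|^m\le\frac{|F(z)|^2}{\log(e/|F(z)|)}
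\quad\text{for all }z\in\D,
\end{align*}
the right side being $0$ where $F=0$. Then there are $g_1,g_2,\ldots\in\Ma$ with
\[
F\cdot G=H^m\qquad\text{and}\qquad\|M_G\|\le C(1+m\|M_H\|).
\]
\end{theorem}

\begin{theorem}
Let $0<\alpha\le1$, let $m\ge1$ be an integer, and let
$\varphi:[0,1]\to[0,\infty)$ be nondecreasing, with
\begin{equation}\label{limsup}
\limsup_{s\to0}\ \varphi(s)\,s^{-2}\log(1/s)=\infty .
\end{equation}
Then there are $H,f_1,f_2\in\Ma$ such that $\|M_F\|\le1$ and
$|H|^m\le\varphi(|F|)$ on $\D$, but $H^m$ is not in the ideal of $\Ma$ generated
by $f_1,f_2$.
\end{theorem}

So for $m\ge2$ and nondecreasing $\varphi$, the conditions (a) and
$|H|^m\le\varphi(|F|)$ force $H^m$ into the ideal if and only if
$\varphi(s)=O(s^2/\log(1/s))$ as $s\to0$. Since $s\log(e/s)\le1$ on $(0,1]$, the
case $m=3$ of Theorem 1 contains the main theorems of [BT1] and [BT2]. Their
hypothesis $|H|\le|F|$ can be weakened, for example, to $|H|\le|F|^p$ with any
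$p>2/3$, but not with $p=2/3$. Theorem 2 with $m=2$ and $\varphi(s)=s^2$ shows that
Wolff's problem on the square has a negative answer in $\mathcal M(\mathcal D)$.

\medskip
The proof of Theorem 1 has two steps. First we find a bounded analytic solution
with $|G_0|\le C|F|$ on $\T$, using the usual $\db$ correction and a Carleson
measure estimate. Then we change it into a solution whose mean oscillation, at each
point of $\D$, is dominated by those of $F$ and $H$. Such a solution is
automatically a multiplier. We need three lemmas. The first uses a bounded
superharmonic function, in the spirit of Uchiyama's lemma and its variants in [T2].

\begin{lemma}
Let $0<\alpha\le1$, $\|M_F\|\le1$ and $F\not\equiv0$. Off the zeros of $F$, put
\[
\kappa=\frac{(|F|^2|F'|^2-|\langle F',F\rangle|^2)^{1/2}}{|F|^2},\qquad
t=\log\frac e{|F|}.
\]
Then $\int_\D|h|^2\,(\kappa/t)\,dA\le C\int_\T|h|^2d\sigma$ for all $h\in H^2(\D)$.
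\end{lemma}

\begin{proof}
We first show, assuming only $\|F\|_\infty\le1$, that
\begin{equation}\label{mass}
\int_\D\frac\kappa t\,dA\le C(1+[F]_\alpha).
\end{equation}
Let $\tau=4+\log\frac1{1-|z|^2}$ and $\rho=1/\tau$. Differentiating, we get
\[
-\partial\db t=\frac{\kappa^2}2,\qquad
-\partial\db\rho=\frac{1-2|z|^2/\tau}{\tau^2(1-|z|^2)^2}
\ge\frac1{2\tau^2(1-|z|^2)^2}.
\]
Put $y=\sqrt{t\rho}$ and $U=y/(1+y)$. As a function of $(t,\rho)$, $U$ is concave
and increasing in each variable. Therefore
\[
-\partial\db U\ge\frac y{4(1+y)^2}
\left(\frac{\kappa^2}t+\frac1{\tau(1-|z|^2)^2}\right)
\ge\frac{y^2}{2(1+y)^2}\,\frac{\kappa}{t\,(1-|z|^2)} .
\]
Since $0\le U\le1$, it extends superharmonically across the zeros of $F$, and the
Riesz decomposition gives $\int_\D(-\partial\db U)(1-|z|^2)\,dA\le\pi$. This bounds
the integral of $\kappa/t$ over the set where $y^2\ge\alpha/4$. Elsewhere
$t<\alpha\tau/4$, so
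\[
\kappa/t\le|F'|/|F|\le|F'|\,(1-|z|^2)^{-\alpha/4}.
\]
By the Cauchy--Schwarz inequality, the integral of the last function is at most
$C[F]_\alpha(\int_\D(1-|z|^2)^{-1+\alpha/2}dA)^{1/2}$. This proves \eqref{mass}.

The functions $h_a=(\beta_a')^{(1-\alpha)/2}$, $a\in\D$, are bounded in $\Da$. By
\eqref{carl}, $[F\circ\beta_a]_\alpha^2\le C\int_\D|F'h_a|^2dA_\alpha\le C$. Apply
\eqref{mass} to $F\circ\beta_a$ and change variables. We obtain
\[
\sup_{a\in\D}\int_\D\frac{1-|a|^2}{|1-\bar az|^2}\,\frac\kappa t\,dA\le C,
\]
and the lemma follows from Carleson's embedding theorem [G].
\end{proof}

Let $\mathcal E$ be a separable Hilbert space. On $L^2(\T,\mathcal E)$, let $P_+$
be the projection onto the nonnegative frequencies and let $P_-=I-P_+$. Write $f(z)$
for the Poisson integral of $f$, and put
\[
k_z(\zeta)=\frac{\sqrt{1-|z|^2}}{1-\bar z\zeta},\qquad
\omega_z(f)=\|(f-f(z))k_z\|_2=\min_{x\in\mathcal E}\|(f-x)k_z\|_2 .
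\]
If $f$ has no positive frequencies, then $\omega_z(f)=\|P_-(fk_z)\|_2$. For
$\phi\in L^\infty(\T,\mathcal E)$, the Hankel operator $\Gamma_\phi h=P_-(\phi h)$
acts on scalar functions $h\in H^2(\D)$.

The function in the next lemma is the central solution of Nehari's problem, due to
Adamjan, Arov and Krein [AAK]. That such solutions inherit regularity from the
symbol is a known principle; see Peller and Khrushchev [PK], and compare [To] for
corona problems. We need it as an inequality at each point, and we include the
whole proof.

\begin{lemma}
For $\phi\in L^\infty(\T,\mathcal E)$ there is a function $\phi^\sharp$ such that
$\phi^\sharp-\phi$ is bounded and analytic,
$\|\phi^\sharp\|_\infty\le2\|\Gamma_\phi\|$, and
\[
\omega_z(\phi^\sharp)\le4\,\|\Gamma_\phi k_z\|_2\quad\text{for all }z\in\D.
\]
\end{lemma}

\begin{proof}
If $\Gamma=\Gamma_\phi$ is zero, take $\phi^\sharp=0$. Otherwise we may assume that
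$\|\Gamma\|=1/2$. Put $p=(I-\Gamma^*\Gamma)^{-1}1$ and $q=\Gamma p$. The inner
product $\mathcal Q(f,g)=\langle(I-\Gamma^*\Gamma)f,g\rangle$ satisfies
$\mathcal Q(f,p)=f(0)$, and $p(0)\ge1$. For $j\ge0$,
\[
\int_\T\zeta^j(|p|^2-|q|^2)\,d\sigma=\mathcal Q(\zeta^jp,p),
\]
so $|p|^2=|q|^2+p(0)$ a.e. Write $p=\theta p_0$ with $\theta$ inner and $p_0$ outer.
Since $\Gamma p=P_-(\theta\,\Gamma p_0)$, we have
$\mathcal Q(p_0,p_0)\le\mathcal Q(p,p)$. Hence
$|p_0(0)|=|\mathcal Q(p_0,p)|\le\mathcal Q(p,p)=p(0)$, and $\theta$ is constant.
Thus $p$ is outer and $1/p\in H^\infty(\D)$. For each unit vector $x$, the function
$\langle x,q\rangle/p$ is analytic and bounded by $1$, so $|q(z)|\le|p(z)|$ on $\D$.
Put $\phi^\sharp=q/p$ on $\T$. Then $|\phi^\sharp|\le1$, and
$\phi-\phi^\sharp=P_+(\phi p)/p$ is analytic.

Fix $z$ and let $\gamma=\|\Gamma k_z\|_2$. Splitting $p$ as $p(z)+(p-p(z))$, we get
\[
\omega_z(q)=\|\Gamma(pk_z)\|_2\le|p(z)|\gamma+\tfrac12\omega_z(p).
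\]
Next, $p=1+\Gamma^*q=1+P_+\langle q,\phi\rangle$, so $\bar p-\langle\phi,q\rangle$
is analytic. With $g=(q-q(z))\bar k_z$, it follows that
\[
P_-(\bar pk_z)=\langle\Gamma k_z,q(z)\rangle+P_-\langle\phi,g\rangle,
\]
the inner products being taken pointwise in $\mathcal E$. As $g$ has no positive
frequencies,
$\|P_-\langle\phi,g\rangle\|_2=\|\Gamma^*(\bar\zeta g)\|_2\le\frac12\omega_z(q)$.
Thus
\[
\omega_z(p)\le|q(z)|\gamma+\tfrac12\omega_z(q).
\]
Adding the two estimates gives $\omega_z(p)+\omega_z(q)\le4|p(z)|\gamma$. The
identity
\[
\phi^\sharp-\frac{q(z)}{p(z)}=\frac{(q-q(z))-\phi^\sharp\,(p-p(z))}{p(z)}
\]
completes the proof.
\end{proof}

From now on $\mathcal E$ is the space of antisymmetric Hilbert--Schmidt matrices on
$l^2$. For $x,y\in l^2$, define $x\wedge y\in\mathcal E$ by
$(x\wedge y)u=(y\cdot u)x-(x\cdot u)y$. Then
$|x\wedge y|^2=2(|x|^2|y|^2-|\langle x,y\rangle|^2)$, and $u\cdot Tu=0$ for
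$T\in\mathcal E$. We will also use the identity
\begin{equation}\label{inv}
\left|\frac{\bar x}{|x|^2}-\frac{\bar y}{|y|^2}\right|=\frac{|x-y|}{|x|\,|y|}.
\end{equation}

\begin{lemma}
Let $F\not\equiv0$ and $G_0$ be bounded analytic $l^2$-valued functions with
$|G_0|\le K|F|$ a.e.\ on $\T$. Put $\Phi=F\cdot G_0$ and $v=\bar F/|F|^2$. Then
there is a bounded analytic $G$ such that $F\cdot G=\Phi$, $|G|\le4K|F|$ a.e.\ on
$\T$, and
\[
\omega_z(G)\le\omega_z(\Phi v)+9K\,\omega_z(F)\quad\text{for all }z\in\D.
\]
\end{lemma}

\begin{proof}
On $\T$ let $\phi=v\wedge G_0$. Then $|\phi|\le\sqrt2K$ and $\phi F=\Phi v-G_0$.
The function
\[
G=\Phi v-\phi^\sharp F=G_0-(\phi^\sharp-\phi)F
\]
is analytic, solves $F\cdot G=\Phi$, and satisfies $|G|\le4K|F|$ on $\T$. If
$F(z)\ne0$, let $x=\overline{F(z)}/|F(z)|^2$. Since $x\wedge G_0$ is analytic,
\eqref{inv} gives
\[
\|\Gamma_\phi k_z\|_2\le\|((v-x)\wedge G_0)k_z\|_2
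\le\sqrt2K\,\omega_z(F)/|F(z)|.
\]
So by Lemma 2, whether or not $F(z)=0$,
\[
\omega_z(\phi^\sharp F)\le\|\phi^\sharp\|_\infty\,\omega_z(F)
+|F(z)|\,\omega_z(\phi^\sharp)\le6\sqrt2K\,\omega_z(F).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem 1]
We may assume that $F\not\equiv0$. Suppose first that $F$ and $H$ are analytic near
$\cD$ and that $F$ has no zeros on $\T$. Put $\Phi=H^m$, $v=\bar F/|F|^2$ and
\[
W=\Phi\,\db v\wedge v=\Phi\,\overline{F'\wedge F}/|F|^4 .
\]
Write $F=bF_0$, where $b$ is a polynomial and $F_0$ has no zeros on $\cD$. By (b),
$\Phi/b^2$ is analytic, so $\Phi v$ and $W$ are smooth on $\cD$. Also
$WF=\db(\Phi v)$ and $|W|\le\sqrt2\,\kappa/t$.

Let $\phi(z)=\frac1\pi\int_\D W(u)(z-u)^{-1}dA(u)$. Then $\phi$ is continuous on
$\cD$ and $\db\phi=W$, so $\Phi v-\phi F$ is analytic. For a scalar polynomial $h$
and an $\mathcal E$-valued polynomial $g$, Cauchy's formula and Lemma 1 give
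\[
\left|\int_\T\langle\phi h,\overline{\zeta g}\rangle\,d\sigma\right|
=\frac1\pi\left|\int_\D h\,\langle W,\bar g\rangle\,dA\right|\le C\|h\|_2\|g\|_2 .
\]
Thus $\|\Gamma_\phi\|\le C$. By Lemma 2, $G_0=\Phi v-\phi^\sharp F$ is the boundary
function of a bounded analytic solution of $F\cdot G_0=\Phi$, and $|G_0|\le C|F|$
on $\T$. Let $G$ be the solution furnished by Lemma 3.

To estimate $\omega_z(\Phi v)$, suppose that $|y|\le|x|\le1$, $|a|^m\le|x|^2$ and
$|a_1|^m\le|y|^2$. Since $m\ge2$, we have $\max(|a|,|a_1|)^{m-1}\le|x|$. By
\eqref{inv},
\[
\left|\frac{a^m\bar x}{|x|^2}-\frac{a_1^m\bar y}{|y|^2}\right|
\le\frac{|a^m-a_1^m|}{|x|}+|a_1|^m\frac{|x-y|}{|x||y|}\le m|a-a_1|+|x-y|,
\]
where quotients with zero denominator are read as $0$. Hence
$\omega_z(\Phi v)\le m\,\omega_z(H)+\omega_z(F)$, and so
\begin{equation}\label{osc}
\|G\|_\infty\le C,\qquad\omega_z(G)\le C\,\omega_z(F)+m\,\omega_z(H).
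\end{equation}

If $X$ is bounded and analytic and $h$ is a polynomial, then $\omega_z(hX)$ and
$|h(z)|\,\omega_z(X)$ differ by at most $\|X\|_\infty\omega_z(h)$. Applying this to
$G$, $F$ and $H$ in \eqref{osc}, we get
\begin{equation}\label{osch}
\omega_z(hG)\le C\,\omega_z(hF)+m\,\omega_z(hH)+(C+m\|M_H\|)\,\omega_z(h).
\end{equation}
For $f=\sum a_nz^n$ we have
$\int_\T\omega_{r\zeta}(f)^2d\sigma(\zeta)=\sum(1-r^{2n})|a_n|^2$. Dividing by
$1-r^2$ and letting $r\uparrow1$ gives $[f]_1^2$. For $0<\alpha<1$, integrating
against $(1-r)^{-1-\alpha}dr$ gives a quantity comparable to $[f]_\alpha^2$. In both
cases \eqref{osch} yields $\|hG\|_\alpha\le C(1+m\|M_H\|)\|h\|_\alpha$.

In general, apply this to $F(rz)$ and $H(rz)$, where $r\uparrow1$ through radii for
which $F$ has no zeros on $r\T$. A dilation is an average of rotations, so it does
not increase multiplier norms. A subsequence of the resulting solutions converges
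weakly in $l^2$, at each point of $\D$, to an analytic $G$ with $F\cdot G=H^m$.
Fatou's lemma preserves the bound on $\|M_G\|$.
\end{proof}

\bigskip
We turn to Theorem 2. As in [T1], the plan is to construct corona data which have
only large solutions, and then to combine a sequence of them into one example. Our
data come from a different source, the Rudin--Shapiro recursion [R]. The
construction was suggested by the holomorphic martingale approach to the corona
theorem of Varopoulos [V], although no probability is needed.

For $x=(x_1,x_2)\in\C^2$ let $Jx=(-\bar x_2,\bar x_1)$. Then $Jx\perp x$ and
$\det(x,Jx)=|x|^2$, so for $x\neq0$
\begin{equation}\label{dec}
y=\frac{\langle y,x\rangle}{|x|^2}\,x+\frac{\det(x,y)}{|x|^2}\,Jx .
\end{equation}
Note also that $F\cdot G=\det(F,V)$, where $V=(-g_2,g_1)$.

\begin{lemma}
Let $N\ge1$ and $0<c_0\le c_1\le\dots\le c_N\le1$. There are an integer $q$,
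depending only on $c_0$, and $\C^2$-valued polynomials $X,Y$ of degree at most
$q^N$ for which $\Delta=\det(X,Y)$ and $\mu=\langle Y,X\rangle/|X|^2$ have these
properties.
\begin{enumerate}
\item[(i)] On $\T$ we have $|X|^2=2^N$, $|\Delta|\le2^N$ and $|\mu|\le N$. Also
\[
\Delta(0)=c_0,\qquad\int_\T\zeta\mu\,d\sigma=\tfrac12(c_1+\dots+c_N).
\]
\item[(ii)] For each $z\in\cD$ there is $k\in\{0,\dots,N\}$ such that
\[
|X(z)|\ge2^{k/2-1},\qquad|Y(z)|\le3N2^{k/2},\qquad|\Delta(z)|\le2^{k+1}c_k .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q\ge4$ and $n_k=q^k$. Start with $X_0=(1,0)$ and $Y_0=(0,c_0)$. Writing
$\Delta_k,\mu_k$ for the functions associated with $X_k,Y_k$, define on $\T$
\[
X_k=X_{k-1}+\zeta^{n_k}JX_{k-1},\qquad
Y_k=Y_{k-1}+(\mu_{k-1}+c_k\bar\zeta)\,\zeta^{n_k}JX_{k-1}.
\]
Then $|X_k|^2=2^k$. By \eqref{dec},
$Y_k=\mu_{k-1}X_k+(2^{1-k}\Delta_{k-1}+c_k\zeta^{n_k-1})JX_{k-1}$. Hence
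\[
\Delta_k=\Delta_{k-1}+2^{k-1}c_k\zeta^{n_k-1},\qquad
\mu_k=\mu_{k-1}+\tfrac12c_k\bar\zeta+2^{-k}\Delta_{k-1}\bar\zeta^{\,n_k}.
\]
By induction, $\Delta_k$ is a polynomial of degree less than $n_k$ with
$|\Delta_k|\le2^kc_k$, while $\mu_k$ has frequencies in $[-n_k,-1]$ and
$|\mu_k|\le k$. Also $X_k-X_{k-1}$ and $Y_k-Y_{k-1}$ have frequencies in
$[n_k-2n_{k-1},n_k]\subset[n_k/2,n_k]$, so $X_k$ and $Y_k$ are polynomials. Take
$X=X_N$ and $Y=Y_N$. The last term in the formula for $\mu_k$ has no frequency $-1$,
so (i) holds.

For (ii), write $z=e^{-x}\zeta$ with $0\le x\le\infty$. Let $k$ be the largest
integer in $[1,N]$ with $x\le q^{1/2-k}$, or $k=0$ if there is none. For $k<j\le N$
we have $|z|^{n_j/2}\le\exp(-q^{j-k-1/2}/2)$. By the Schwarz lemma, the values of
$X-X_k$, $Y-Y_k$ and $\Delta-\Delta_k$ at $z$ are bounded by $\eps_q2^{k/2}$,
$\eps_qN2^{k/2}$ and $\eps_q2^k$, respectively, where
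\[
\eps_q=\sum_{l\ge1}2^l\exp(-q^{l-1/2}/2)\longrightarrow0\quad\text{as }q\to\infty .
\]
Since $|Y_k|\le(k+1)2^{k/2}$ by \eqref{dec}, the two upper bounds hold once
$\eps_q\le c_0$. For $k\ge1$, write $X_k=X_{k-1}+z^{n_k-n_{k-1}}Z$, where $Z$ is the
polynomial equal to $\zeta^{n_{k-1}}JX_{k-1}$ on $\T$. Both $X_{k-1}$ and $Z$ have
degree at most $n_{k-1}$, and $xn_{k-1}\le q^{-1/2}$. By Bernstein's inequality,
each changes by at most $q^{-1/2}2^{(k-1)/2}$ between $z$ and $\zeta$. They are
orthogonal at $\zeta$, so $|X_k(z)|\ge(1-2q^{-1/2})2^{(k-1)/2}$. Together with
$|X_0|=1$, this gives the lower bound for large $q$.
\end{proof}

To get corona data we would like to divide by $\sqrt\Delta$. We avoid the zeros of
$\Delta$ by passing to a covering surface. For Dirichlet space it is essential that
all bounds remain exponential in $N$.

\begin{lemma}
There is an absolute constant $C$ such that for every $N\ge1$ there are analytic
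functions $X,Y$ with values in $\C^2$, and a scalar analytic function $\xi$, on the
disk $|z|<1+e^{-CN}$, which satisfy there
\[
\det(X,Y)=1,\qquad1\le|X|\le e^{CN},\qquad|Y|\le e^{CN},\qquad|\xi|\le1,
\]
and for which $\xi(0)=0$ and $|\int_\T\xi\mu\,d\sigma|\ge N/32$, where
$\mu=\langle Y,X\rangle/|X|^2$.
\end{lemma}

\begin{proof}
Take $X,Y,\Delta,\mu$ from Lemma 4 with all $c_k=1$. Then $|X|\ge1/2$,
$|\Delta|\le8|X|^2$ and $|\mu|\le6N$ on $\cD$. Let $u(w)=w\mu(w)$ on $\cD$, and let
$\tilde u$ be the harmonic polynomial equal to $u$ on $\T$. Thus $\tilde u(0)=N/2$
and $|\tilde u|\le N$. By Bernstein's inequality, $\Delta$ and $u-\tilde u$ have
Lipschitz constants at most $L=e^{C_1N}$ on $\cD$, with $C_1>0$ absolute. Hence
\begin{equation}\label{uu}
|u-\tilde u|\le7N\chi,\qquad\text{where }\chi(w)=\min\{1,L(1-|w|)\}.
\end{equation}

Put $\lambda=2^{-100N}$, $d=\lambda/L$ and $r=(1-d^{100})^{1/2}$. Let $\Omega$ be
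the component of $\{w\in\D:|\Delta(w)|>\lambda\}$ containing $0$, and let
$\Pi:\D\to\Omega$ be a universal covering map with $\Pi(0)=0$. The Schwarz lemma,
applied to $\Pi$ and to its local inverses, gives
\begin{equation}\label{cov}
|\Pi'(0)|\le1,\qquad(1-|z|^2)|\Pi'(z)|\ge\operatorname{dist}(\Pi(z),\partial\Omega).
\end{equation}
Let $h$ be harmonic on $|z|<r$ with boundary values $\chi\circ\Pi$. As $\chi$ is
superharmonic, $h\le\chi\circ\Pi\le1$. We claim that $h(0)\le3/100$.

Since $\Delta(0)=1$, we have $\operatorname{dist}(0,\partial\Omega)>d$. Let $U$ be
the component containing $0$ of
$\{|z|<r:\operatorname{dist}(\Pi(z),\partial\Omega)>d\}$. The functions
\[
h_1=\frac{\log(2^N/|\Delta\circ\Pi|)}{\log(2^N/(2\lambda))},\qquad
h_2=\frac{\log(|\Pi'|/d)}{\log(1/(1-r^2))}
\]
are harmonic on $\D$, nonnegative on $\overline U$, and at most $1/100$ at $0$. Let
$z\in\partial U$. If $|z|=r$, then $h_2(z)\ge1$ by \eqref{cov}. Otherwise $\Pi(z)$
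is at distance $d$ from a point of $\partial\Omega$. If that point is on $\T$, then
$h(z)\le Ld\le1/100$. If it is not, then $|\Delta(\Pi(z))|\le2\lambda$ and
$h_1(z)\ge1$. So $h\le1/100+h_1+h_2$ on $\partial U$, and the claim follows from the
maximum principle.

Put $\xi(z)=\Pi(rz)$ for $|z|<1/r$. The mean of $\tilde u\circ\xi$ over $\T$ is
$N/2$, so \eqref{uu} and the claim give $|\int_\T u\circ\xi\,d\sigma|\ge N/4$. Let
$s$ be an analytic square root of $\Delta\circ\xi$; then $|s|^2>\lambda$. The pair
$\sqrt8\,(X\circ\xi)/s$, $(Y\circ\xi)/(\sqrt8\,s)$ has the required properties,
since its function $\mu$ is $(\mu\circ\xi)/8$.
\end{proof}

One more step, of high frequency, turns this obstruction into a lower bound in
$\Da$.

\begin{lemma}
Let $0\le\alpha\le1$. For every sufficiently small $\eps>0$ there is a
$\C^2$-valued polynomial $P$ of degree at most $\eps^{-2}$ such that $\|M_P\|\le1$,
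$|P|\ge\eps$ on $\cD$, and each $G\in\Da\oplus\Da$ with $P\cdot G=1$ satisfies
\begin{equation}\label{low}
[G]_\alpha+\frac{|G(0)|}{\log(1/\eps)}\ge c\,\eps^{-2}\log\frac1\eps .
\end{equation}
\end{lemma}

\begin{proof}
Take $X,Y,\xi,\mu$ from Lemma 5. Let $E$ be the outer function with $|E|=|X|$ on
$\T$ and $E(0)>0$, and let $\Theta=\xi X/E$. Then $|E|\ge1$ and $|\Theta|\le1$.
The norm
\[
\|f\|_*=\sum_k(1+|k|)|\hat f(k)|\le C\|f\|_{C^2(\T)}
\]
is submultiplicative, and $\|\log E\|_{C^2(\T)}\le C\|\log|X|\|_{C^3(\T)}$. So by
Cauchy's estimates, the $*$-norms of $X,Y,E,\Theta,\mu$ and the Lipschitz constant
of $\mu$ on $\cD$ are at most $L=e^{C_2N}$, with $C_2$ absolute. Given a large even
integer $n$, we choose $N=\lfloor(\log n)/(20C_2)\rfloor$, so that $L\le n^{1/20}$.

Let $\nu(z)=\sum_{|k|\le n/2}\hat\mu(k)z^k$. The function
\[
S=X+\sqrt n\,z^nE\,(Y-\nu X)
\]
is analytic on $\D$. Let $P_n$ be its Taylor polynomial of degree $2n$. Then
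$\|S-P_n\|_\infty\le CL^3/\sqrt n$. On $\T$ we have $|\nu-\mu|\le2L/n$. For
$0\le\rho\le1$ and $|k|\le n/2$ we have $|\rho^{n+k}-\rho^n|\le2|k|/n$ and
$\rho^n(1-\rho)\le1/n$. Comparing the values at $\rho\zeta$ and $\zeta$, we find
that $|z^n\nu(z)-z^n\mu(z)|\le5L/n$ on $\cD$. Thus, uniformly on $\cD$,
\[
P_n=X+\sqrt n\,z^nE\,(Y-\mu X)+o(1)\qquad(n\to\infty).
\]
By \eqref{dec}, $Y-\mu X$ is orthogonal to $X$ and has length $1/|X|$. So for large
$n$ we have $|P_n|\ge1/2$ on $\cD$ and $|P_n|\le2\sqrt n$ on $\T$. It follows that
$|P_n'(z)|\le C\sqrt n\min\{n,(1-|z|)^{-1}\}$. For $\alpha>0$, integration over
circles gives $\int_\D|P_n'h|^2dA_\alpha\le Cn^{1+\alpha}\int_\T|h|^2d\sigma$.
Therefore, for every $\alpha\in[0,1]$, there is $C_3\ge1$ with
\begin{equation}\label{Pn}
\|M_{P_n}\|\le C_3\,n^{(1+\alpha)/2}.
\end{equation}

Now let $V\in\Da\oplus\Da$ satisfy $\det(P_n,V)=1$. Write $V=aX+bY$, where
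$a=\det(V,Y)$ and $b=\det(X,V)$. As power series at $0$,
\[
b-\sqrt n\,z^nE\,(a+\nu b)=\det(S,V)\equiv1\pmod{z^{2n+1}}.
\]
So $b-1$ vanishes to order at least $n/2$, and $\nu(b-1)$ is analytic at $0$.
Multiplying by $\xi/E$, which vanishes at $0$, we obtain
\[
\det(\Theta,V)-\xi/E\equiv\sqrt n\,z^n\xi\nu\pmod{z^{n+1}}.
\]
The $n$th coefficient on the right is $\sqrt n\int_\T\xi\nu\,d\sigma$. Since
$|\xi/E|\le1$, Lemma 5 gives, for large $n$,
\[
\frac{N\sqrt n}{64}\le\sum_{k=0}^n|\hat\Theta(n-k)|\,|\hat V(k)|
\le\Big(\frac n2\Big)^{-\alpha/2}[V]_\alpha+\frac{2L}n\,(|V(0)|+[V]_\alpha).
\]
Here we used $|\Theta|\le1$ for the terms $k\ge n/2$ and $\|\Theta\|_*\le L$ for the
others. Hence
\begin{equation}\label{V}
[V]_\alpha+n^{-1/4}|V(0)|\ge c\,n^{(1+\alpha)/2}\log n .
\end{equation}
Finally, let $n$ be the largest even integer with
$C_3n^{(1+\alpha)/2}\le1/(2\eps)$, and put $P=2\eps P_n$. Then $2n\le\eps^{-2}$, and
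the lemma follows from \eqref{Pn} and from \eqref{V} with $V=2\eps(-g_2,g_1)$.
\end{proof}

We will place these polynomials closer and closer to the point $1$. The next lemma
measures the effect on norms. For $a<1$ close to $1$, let
$\Lambda_a=(\log\frac1{1-a})^{1/2}$ if $\alpha=1$, and let $\Lambda_a=1$ if
$\alpha<1$. For small $\eta>0$, let
\[
p_\eta(z)=\frac1{z\log(1/\eta)}\,\log\frac1{1-(1-\eta)z}.
\]

\begin{lemma}
Let $0\le\alpha\le1$ and let $G$ be a column multiplier.
\begin{enumerate}
\item[(i)] $\|M_{G\circ\beta_a}\|\le C\Lambda_a\|M_G\|$.
\item[(ii)] If $0<r\le1-\sqrt{1-a}$ and $\tilde G(w)=G(\beta_a(rw))$, then
$\Lambda_a[\tilde G]_\alpha\le C\|M_G\|$.
\item[(iii)] $p_\eta(1)=1$ and $\|M_{p_\eta}\|\le C$. On $\cD$ we have
\[
|p_\eta'(z)|\le\frac1\eta,\qquad|p_\eta(z)|\le C\,\frac{\log(4/|1-z|)}{\log(1/\eta)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $\alpha<1$, (i) follows from the unitary operators described after \eqref{carl},
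and (ii) follows from (i). Let $\alpha=1$. Then (i) holds because
\[
[h\,(G\circ\beta_a)]_1=[(h\circ\beta_a)\,G]_1\le\|M_G\|\,(|h(a)|^2+2[h]_1^2)^{1/2}
\]
and $|h(a)|\le C\Lambda_a\|h\|_1$. For (ii), use \eqref{carl} with
$h=\Lambda_a^{-1}\log\frac1{1-az}$, whose norm is bounded. On $\beta_a(r\D)$ we have
$|1-az|\le(1-a^2)/(1-r)\le2\sqrt{1-a}$, so $|h|\ge\Lambda_a/4$ there.

In (iii), $p_\eta=K_w/K_w(1)$, where $w=1-\eta$ and
$K_w(z)=\sum(z\bar w)^n/(n+1)$ is the kernel of $\mathcal D$. The pointwise bounds
follow from this series and from $|1-wz|\ge|1-z|/2$. By the complete Pick property
[AM], $1-1/K_w(z)=\langle b(z),b(w)\rangle$ for a contractive row multiplier $b$ of
$\mathcal D$. A geometric series shows that the multiplier norm of $K_w$ on
$\mathcal D$ is at most $(1-|b(w)|)^{-1}\le2K_w(w)\le2K_w(1)$. Interpolation between
$\mathcal D_0$ and $\mathcal D_1$ gives the other values of $\alpha$.
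\end{proof}

In proving Theorem 2 we may replace $\varphi(s)$ by
$\min\{s^2,\frac2s\int_{s/2}^s\varphi\}$, which is a nondecreasing minorant still
satisfying \eqref{limsup}. So assume that $\varphi$ is continuous and
$0<\varphi(s)\le s^2$ for $s>0$, and put $\varphi(s)=\varphi(1)$ for $s>1$. Call
$(F,H)$ \emph{admissible} if $F=(f_1,f_2)$ and $H$ are analytic near $\cD$,
$H(1)=0$, and $|H|^m<\varphi(|F|)$ on $\cD$.

\begin{lemma}
Given an admissible pair $(F,H)$ and numbers $\theta,K>0$, there is an admissible
pair $(F_*,H_*)$ such that
\begin{enumerate}
\item[(i)] $\|M_{F_*-F}\|\le C(|F(1)|+\theta)$ and $\|M_{H_*-H}\|\le\theta$;
\item[(ii)] $|F_*(1)|\le2\theta$, and $|F_*-F|\le3\theta$ for $|z|\le1/2$;
\item[(iii)] the equation $F_*\cdot G=H_*^m$ has no solution with $\|M_G\|\le K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $\theta<1$ so small that the inequality $|H|^m<\varphi(|F|)$ survives
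changes of size $3\theta$ in the values of $F$ and $H$. Fix a large integer
$l\ge20$, depending on $F$ and $\theta$. Let $\delta\to0$ along a sequence on which
$\varphi(\delta)\delta^{-2}\log(1/\delta)\to\infty$. All assertions below are for
small $\delta$ in this sequence, and the constants in $O(\cdot)$ do not depend on
$\delta$. Put
\begin{gather*}
\eta=\delta^l,\qquad a=1-\delta^{2l},\qquad b=1-\delta^{3l},\qquad r=1-\delta^7,\\
\lambda=\theta/\Lambda_a,\qquad\eps=4\delta/\lambda,\qquad v=F(1).
\end{gather*}
Then $\delta\le\eps\le\sqrt\delta$. Take $P$ from Lemma 6 and let $R(w)=P(w/r)$.
The degree of $P$ is at most $\delta^{-2}$ and its coefficients have norm at most
$1$, so
\[
\|M_{R-P}\|\le\sum_{k\le\delta^{-2}}(r^{-k}-1)\sqrt{k+1}=O(\delta^2).
\]
Hence $\|M_R\|\le2$, and $|R|\ge\eps/2$ and $|R'|\le2\delta^{-2}$ on $\cD$. After
multiplying $P$ by a constant unitary matrix, we may assume that $R(1)\perp v$.
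Define
\[
F_*=F-p_\eta v+\lambda\,R\circ\beta_a,\qquad
H_*=H+\tfrac14\varphi(\delta)^{1/m}\chi_b,
\]
where $\chi_b(z)=(1-z)/(1-bz)=(1+\beta_b(z))/(1+b)$. Then $H_*(1)=0$, and on $\cD$
\begin{equation}\label{el}
|\chi_b|\le2,\qquad|1-\chi_b(z)|\le\frac{2(1-b)}{|1-z|},\qquad
|1-\beta_a(z)|\le\frac{4(1-a)}{|1-z|}.
\end{equation}
Part (i) follows from Lemma 7, because $\varphi(\delta)^{1/m}\Lambda_b\to0$.

Where $|1-z|\ge\delta^3$, we have $|p_\eta v|\le C|v|/l\le\theta$ by the choice of
$l$. This gives (ii), and it gives $|H_*|^m<\varphi(|F_*|)$ at these points. Where
$|1-z|<\delta^3$, we have $H=O(\delta^3)$, so $|H_*|^m<\varphi(\delta)$; also
\[
F_*=(1-p_\eta)v+\lambda\,R\circ\beta_a+O(\delta^3).
\]
If $|1-z|\le\delta^{l+3}$, the first term is $O(\delta^3)$. If not, then
$R\circ\beta_a=R(1)+O(\delta^{l-5})$ by \eqref{el}, and $R(1)$ is orthogonal to the
first term. Since $\lambda|R|\ge2\delta$, we get $|F_*|\ge\delta$ in both cases. So
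$(F_*,H_*)$ is admissible.

Suppose that $F_*\cdot G=H_*^m$ and $\|M_G\|\le K$. For $|w|\le1-\delta^7/2$, the
point $z=\beta_a(w)$ satisfies $\delta^{2l+7}/4\le|1-z|\le4\delta^{2l-7}$. At such
points $F-p_\eta v$, $H$ and $1-\chi_b$ are all $O(\delta^{l-7})$. Put
$\tilde G(w)=G(\beta_a(rw))$. Since $\varphi(\delta)\ge\delta^3$, we find that
\[
\lambda\,P\cdot\tilde G=4^{-m}\varphi(\delta)\,(1+g),
\]
where $g$ is analytic and $O(\delta^{l-10})$ for $|w|\le1+\delta^7/2$. By Cauchy's
estimate, $g$ and $g'$ are $O(\delta)$ on $\cD$. So $(1+g)^{-1}-1$ has multiplier
norm $O(\delta)$. Lemma 7(ii) now gives $[\tilde G/(1+g)]_\alpha\le CK/\Lambda_a$.
Also $|\tilde G(0)|\le K$ and $\Lambda_a\le\log(1/\eps)$. Thus \eqref{low}, applied
to $4^m\lambda\tilde G/(\varphi(\delta)(1+g))$, yields
\[
\frac{\lambda^2}{\delta^2}\log\frac1\delta
\le\frac{C4^m\lambda K}{\varphi(\delta)\Lambda_a}.
\]
Since $\lambda\Lambda_a=\theta$, this says that
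$\varphi(\delta)\delta^{-2}\log(1/\delta)\le C4^mK/\theta$, which is false for small
$\delta$ in our sequence.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Start with $F_0=(\theta_0,0)$ and $H_0=0$, where $\theta_0>0$ is small. Obtain
$(F_j,H_j)$ from $(F_{j-1},H_{j-1})$ by Lemma 8, with $K=j$ and $\theta=\theta_j$.
There is $\eps_j>0$ such that no analytic pair $(F,H)$ within $\eps_j$ of
$(F_j,H_j)$ on $|z|\le1/2$ admits a solution of $F\cdot G=H^m$ with $\|M_G\|\le j$.
Otherwise Montel's theorem and the identity theorem would contradict Lemma 8(iii).
At each stage we take
\[
\theta_j=\tfrac13\,2^{-j}\min\{\theta_0,\eps_1,\dots,\eps_{j-1}\}.
\]
By Lemma 8(i) and (ii), $F_j$ and $H_j$ converge in multiplier norm to some $F$ and
$H$, and $\|M_F\|\le C\theta_0\le1$. By continuity, $|H|^m\le\varphi(|F|)$. For every
$j$, the pair $(F,H)$ is within $\eps_j$ of $(F_j,H_j)$ on $|z|\le1/2$. So
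$F\cdot G=H^m$ has no solution in multipliers.
\end{proof}

\bigskip
Two further results come out of the same lemmas. Let $K_\alpha(\delta)$ be the least
constant such that $F\cdot G=1$ has a solution with $\|M_G\|\le K_\alpha(\delta)$
whenever $\|M_F\|\le1$ and $|F|\ge\delta$ on $\D$.

\begin{theorem}
For $0\le\alpha\le1$ and all sufficiently small $\delta$,
\[
c\,\delta^{-2}\log(1/\delta)\le K_\alpha(\delta)\le C\,\delta^{-2}\log(1/\delta).
\]
The lower bound holds already for two polynomial generators.
\end{theorem}

\begin{proof}
The lower bound is Lemma 6. For $\alpha>0$ the upper bound is Theorem 1 with $m=2$
and the constant function $H=\delta/\sqrt{\log(e/\delta)}$. For $\alpha=0$ it is
Uchiyama's estimate.
\end{proof}

\begin{theorem}
Let $\psi\ge0$ be bounded and nonincreasing on $[0,\infty)$, with
$\int_0^\infty\psi=\infty$. Then there are $H,f_1,f_2\in H^\infty(\D)$ with $|F|\le1$
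and $|H|\le|F|^2\psi(\log|F|^{-2})$, such that $H$ is not in the ideal of
$H^\infty(\D)$ generated by $f_1,f_2$.
\end{theorem}

\begin{proof}
Replacing $\psi(x)$ by $\min\{1,\int_x^{x+1}\psi\}$, we may assume that $\psi$ is
continuous and $0<\psi\le1$. Put $\varphi(s)=s^2\psi(\log s^{-2})$. It suffices to
prove Lemma 8 for this $\varphi$, with $\alpha=0$ and $m=1$, since the proof of
Theorem 2 then applies unchanged. Let $(F,H)$, $\theta$, $K$ be given, with $\theta$
small as before, and let $v=F(1)$.

Apply Lemma 4 with $c_k=\psi(\log s_k^{-2})$, where $s_k=\theta2^{(k-N)/2-2}$. Put
$P=\theta2^{-N/2}X$ and $Q=\theta^22^{-N-7}\Delta$. Then $0<|P|\le\theta$ and
$|Q|\le\frac14\varphi(|P|/2)$ on $\cD$. Every bounded analytic solution of
$\det(P,V)=Q$ has the form $V=\theta2^{-N/2-7}(Y+gX)$ with $g\in H^\infty(\D)$.
Hence
\[
\|V\|_\infty\ge\theta2^{-7}\|\mu+g\|_{L^\infty(\T)}\ge\theta2^{-8}(c_1+\dots+c_N).
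\]
Since $\int\psi=\infty$, we can fix $N$ so that this exceeds $K$. Multiply $P$ by a
constant unitary matrix so that $P(1)\perp v$. With $a=1-\eta^2$ and $b=1-\eta^3$,
let
\[
F_*=F-p_\eta v+P\circ\beta_a,\qquad H_*=H+\chi_b\,(Q\circ\beta_a),
\]
and let $\eta\to0$. Parts (i) and (ii) of Lemma 8 hold for small $\eta$.

Fix a neighborhood of $1$ on which $|F-v|<\frac14\min|P|$ and
$|H|<\frac12\min\varphi(|P|/2)$. Outside it, $p_\eta\to0$ uniformly, so
$|H_*|<\varphi(|F_*|)$ by the choice of $\theta$. Inside it, $1-p_\eta=o(1)$ where
$|1-z|\le\eta^{3/2}$, and $1-\beta_a=o(1)$ elsewhere. As $P(1)\perp v$, in both cases
$|F_*|\ge\frac12|P\circ\beta_a|$, while $|H_*|<\varphi(\frac12|P\circ\beta_a|)$. So
$(F_*,H_*)$ is admissible. Finally, $F_*\circ\beta_a\to P$ and
$H_*\circ\beta_a\to Q$ locally uniformly on $\D$. Montel's theorem gives part (iii)
for small $\eta$.
\end{proof}

\medskip
We close by noting that the restriction $m\ge2$ in Theorem 1 is needed. Indeed, no
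condition $|H|\le|F|^p$ puts $H$ itself in the ideal of $\mathcal M(\mathcal D)$,
even for one generator. Let $S=\exp(-\frac{1+z}{1-z})$, $f=(1-z)^\eps$ and
$H=(1-z)^{1/2+\eps}S$, with $\eps>0$. A change of variables to the half-plane shows
that, for $r>0$, the integral $\int_\D|1-z|^{-s}|S|^r\,dA$ is finite exactly when
$s<3$. So $f'$ and $H'$ lie in $L^r(dA)$ for some $r>2$. Since
$\mathcal D\subset L^q(dA)$ for all finite $q$, H\"older's inequality shows that $f$
and $H$ are multipliers. We have $|H|\le|f|^{1+1/(2\eps)}$, but the case $s=3$ shows
that $H/f\notin\mathcal D$.

\begin{thebibliography}{AAK}

\bibitem[AAK]{AAK} V. M. Adamjan, D. Z. Arov and M. G. Krein, \emph{Infinite Hankel
matrices and generalized Carath\'eodory--Fej\'er and I. Schur problems}, Funct.
Anal. Appl. \textbf{2} (1968), 269--281.

\bibitem[AM]{AM} J. Agler and J. E. McCarthy, \emph{Pick Interpolation and Hilbert
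Function Spaces}, Amer. Math. Soc., 2002.

\bibitem[BT1]{BT1} D. P. Banjade and T. T. Trent, \emph{Wolff's problem of ideals in
the multiplier algebra on Dirichlet space}, Complex Anal. Oper. Theory \textbf{8}
(2014), 1707--1721; arXiv:1302.5732.

\bibitem[BT2]{BT2} D. P. Banjade and T. T. Trent, \emph{Wolff's problem of ideals in
the multiplier algebra on weighted Dirichlet space}, arXiv:1304.1191.

\bibitem[C]{C} L. Carleson, \emph{Interpolations by bounded analytic functions and
the corona problem}, Ann. of Math. \textbf{76} (1962), 547--559.

\bibitem[G]{G} J. B. Garnett, \emph{Bounded Analytic Functions}, Springer, 2007.

\bibitem[HW]{HW} M. Hartz and B. D. Wick, \emph{Ideal membership in $H^\infty$:
Toeplitz corona approach}, arXiv:1709.07939.

\bibitem[L]{L} S. Luo, \emph{Corona theorem for the Dirichlet-type space},
arXiv:2309.12850.

\bibitem[N]{N} N. K. Nikolski, \emph{Treatise on the Shift Operator}, Springer, 1986.

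\bibitem[PK]{PK} V. V. Peller and S. V. Khrushchev, \emph{Hankel operators, best
approximations, and stationary Gaussian processes}, Russian Math. Surveys
\textbf{37} (1982), 61--144.

\bibitem[R]{R} W. Rudin, \emph{Some theorems on Fourier coefficients}, Proc. Amer.
Math. Soc. \textbf{10} (1959), 855--859.

\bibitem[To]{To} V. A. Tolokonnikov, \emph{The corona theorem in algebras of bounded
analytic functions}, Amer. Math. Soc. Transl. \textbf{149} (1991), 61--95.

\bibitem[T1]{T1} S. Treil, \emph{Estimates in the corona theorem and ideals of
$H^\infty$: a problem of T. Wolff}, J. Anal. Math. \textbf{87} (2002), 481--495.

\bibitem[T2]{T2} S. Treil, \emph{The problem of ideals of $H^\infty$: beyond the
exponent $3/2$}, J. Funct. Anal. \textbf{253} (2007), 220--240; arXiv:math/0702806.

\bibitem[Tr]{Tr} T. T. Trent, \emph{A corona theorem for multipliers on Dirichlet
space}, Integral Equations Operator Theory \textbf{49} (2004), 123--139.

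\bibitem[V]{V} N. Th. Varopoulos, \emph{The Helson--Szeg\H{o} theorem and
$A_p$-functions for Brownian motion and several variables}, J. Funct. Anal.
\textbf{39} (1980), 85--121.

\end{thebibliography}

\end{document}
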